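# Scattering near soliton trains and after soliton collisions for the quartic KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koch and Marzuola proved that small perturbations of one soliton of the quartic KdV equation scatter in the critical space $\dot B^{-1/6}_{2,\infty}$. We prove this for any number of well-separated solitons. The speeds need only be nondecreasing from left to right, and the constants do not depend on them. It follows that soliton resolution is an open property of the initial data. We also prove soliton resolution after the inelastic collisions studied by Martel and Merle: the outcome is exactly two solitons and a nonzero linear wave.

## 1. Introduction

We study real solutions of
$$u_t+(u_{xx}+u^4)_x=0. \tag{1.1}$$
The solitons are $Q_c(x-y-ct)$ with $c>0$, where
$$Q_c(x)=(5c/2)^{1/3}\operatorname{sech}^{2/3}(3\sqrt c\,x/2),\qquad Q_c''+Q_c^4=cQ_c .$$
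Let $S(t)=e^{-t\partial_x^3}$. Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be smooth Littlewood–Paley projections to $\lambda/2\le|\xi|\le2\lambda$. The critical space $B=\dot B^{-1/6}_{2,\infty}$ consists of the $f\in H^{-1}$ with
$$\|f\|_B=\sup_\lambda\lambda^{-1/6}\|P_\lambda f\|_2<\infty .$$
Let $B_0$ be the closure of the Schwartz class in $B$. It contains $\dot H^{-1/6}$.

### Previous results

For one soliton, Tao [T] proved scattering of perturbations that are small in $H^1\cap\dot H^{-1/6}$. Koch and Marzuola [KM] required only smallness in $B$. They also allowed bounded perturbations whose free evolution is small in space-time norms. To my knowledge this is still the strongest scattering theorem near solitons at critical regularity.

For several solitons the following is known.

- Martel, Merle and Tsai [MMT] proved $H^1$ stability and asymptotic stability for fixed, strictly ordered speeds. The convergence holds on a moving half-line and does not describe the radiation.
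- Mizumachi [Mi1] treated two nearly equal solitons with perturbations in weighted spaces.
- Martel [M1] constructed pure multi-solitons. Côte [C] constructed solutions asymptotic to solitons plus a suitable prescribed linear wave.
- Martel and Merle described the collision of two solitons with very different [MM1] or nearly equal [MM2] speeds. They showed that it leaves a nonzero defect. In [MM2, Comment 1] they state the expectation that the defect scatters and contains no further soliton. A related conjecture is in [MM1, Remark 2(4)].

### New results

Given speeds $c_j^0$, positions $y_j^0$ and $w_0\in B$, put $v=S(t)w_0$ and
$$J_T(w_0)=\sup_\lambda\lambda^{-1/6}\|P_\lambda v\|_{L^8([0,T)\times\mathbb R)}+\max_j\sup_y\,(c_j^0)^{2/3}\Big\|\big\langle \sqrt{c_j^0}\,(x-y(t))\big\rangle^{-1}v\Big\|_{L^2([0,\infty)\times\mathbb R)} .$$
Here $y$ runs over Lipschitz paths with $y(0)=y_j^0$ and $c_j^0/2\le\dot y\le2c_j^0$. We always have $J_T(w_0)\lesssim\|w_0\|_B$. The norm $Z$ below is defined in Section 2. It controls $L^\infty_tB$ and the Strichartz and local smoothing norms.

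**Theorem 1.** Let $N\ge0$ and $A>0$. There are $\theta\in(0,1)$ and $\delta_0,C>0$, depending only on $N$ and $A$, with the following property. Suppose that $0<c_1^0\le\dots\le c_N^0$ and
$$\sqrt{c_j^0}\,(y_k^0-y_j^0)\ge D\big(1+\log(c_k^0/c_j^0)\big)\qquad(j<k), \tag{1.2}$$
with $D=\infty$ if $N\le1$. Suppose that $\|w_0\|_B\le A$ and
$$\delta:=J_\infty(w_0)^\theta\|w_0\|_B^{1-\theta}+e^{-\theta D}\le\delta_0 .$$
Then (1.1), with data $\sum_jQ_{c_j^0}(\cdot-y_j^0)+w_0$, has a solution on $[0,\infty)$ of the form
$$u=\sum_jQ_{c_j(t)}(\cdot-y_j(t))+w .$$
The functions $c_j,y_j$ are $C^1$, start from $c_j^0,y_j^0$, and
$$\|w-S(t)w_0\|_Z+\sum_j\left(\frac{\|\dot c_j\|_{L^1}+\|\dot y_j-c_j\|_{L^\infty}}{c_j^0}+\frac{\|\dot y_j-c_j\|_{L^2}}{(c_j^0)^{1/4}}\right)\le C\delta. \tag{1.3}$$
No other solution with these data has such a decomposition. The limits $c_j^+=\lim_{t\to\infty} c_j(t)$ exist, and
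$$y_j(t)/t\to c_j^+,\qquad y_{j+1}(t)-y_j(t)\to\infty . \tag{1.4}$$
There is $w_+\in B$ with $\|w_+-w_0\|_B\le C\delta$ such that
$$u(t)-\sum_jQ_{c_j^+}(\cdot-y_j(t))-S(t)w_+\to0\qquad(t\to\infty) \tag{1.5}$$
in $H^s$ for every $s<-1/6$. If $w_0$ also belongs to one of $B_0$, $\dot H^{-1/6}$, $L^2$, $H^1$, then so does $w_+$, and (1.5) holds in that space.

Up to the choice of norms and modulation equations, the case $N=1$ is the main theorem of [KM]. For $N\ge2$ the speeds may be equal or arbitrarily far apart. No orthogonality is imposed on $w_0$, so small violations of the ordering can be absorbed into $w_0$.

Let $\mathcal R_N$ be the set of $u_0\in B_0$ whose solution exists for all $t\ge0$ and satisfies (1.4) and (1.5), with convergence in $B$, for some $c_j^+>0$, $y_j(t)$ and $w_+\in B_0$. There is no size restriction in this definition.

**Theorem 2.** Every $\mathcal R_N$ is open in $B_0$, and $u_0\mapsto(c_1^+,\dots,c_N^+,w_+)$ is continuous on it.

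For $c_1^->\dots>c_N^->0$ and $x_j\in\mathbb R$, Martel [M1, Theorem 1] constructed the unique $H^1$ solution with
$$u(t)-\sum_jQ_{c_j^-}(\cdot-x_j-c_j^-t)\to0\quad\text{in }H^1\text{ as }t\to-\infty . \tag{1.6}$$
It lies in every $H^s$, and the convergence is exponential in every $H^s$.

**Theorem 3.** For each $N$ there is $\mu_*>0$ with the following property. Suppose that either

(a) $c_N^-/c_1^-\ge1-\mu_*$, or

(b) $N=2$ and $c_2^-/c_1^-\le\mu_*$.

Then the solution (1.6) satisfies (1.4) and (1.5) as $t\to+\infty$, with exactly $N$ solitons and with convergence in $H^1\cap\dot H^{-1/6}$. For $N=2$, the Martel–Merle defect equals $S(t)w_++o(1)$ in $H^1$, and $w_+\ne0$.

Part (a) confirms the expectation in [MM2]. We make no claim about collisions at intermediate speed ratios, or about uniqueness of the solution with given asymptotic data.

### Method

The function spaces, the relaxed orthogonality conditions and the quartic estimate come from [KM], which builds on [G, T]. We prove the version of the quartic estimate that we need. The linear analysis uses the exponential weights of Pego and Weinstein [PW] and Martel's virial identity [M2]. The splitting of a perturbation into a free part and exponentially weighted parts follows [Mi2, MT].

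Two further arguments remove the dependence on the speeds.

1. The local norms at the $N$ solitons satisfy an almost triangular system. It closes using spatial separation alone.
2. The repulsion between solitons, observed in [Mi1, MM2], forces their interaction to be integrable in time even at equal speeds. We prove this with a finite-dimensional version of the mass–energy argument of [MMT].

## 2. Estimates for the Airy equation

Let $I$ be a time interval $[t_0,t_1)$, and extend functions on $I$ by zero. Put $\mathcal Df(t)=\int_{t_0}^tS(t-s)f(s)\,ds$ for $t\in I$. We write $L^qL^r$ for $L^q_tL^r_x$.

The space $U^p$ is the atomic space with atoms $\sum_k1_{I_k}(t)S(t)\phi_k$. Here the $I_k$ are finitely many disjoint half-open subintervals of $I$, and $\sum\|\phi_k\|_2^p=1$. The space $V^p$ consists of the right-continuous $u$ for which $S(-t)u(t)$ has finite $p$-variation in $L^2$. We use the following facts from [HHK, Section 2].

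**(F1)** $U^p\subset V^p\subset L^\infty L^2$, and $U^p\subset U^q$ for $p\le q$. Every $u\in V^2$ is a sum $\sum_{n\ge0}u_n$ with $\|u_n\|_{U^p}\lesssim2^{-n(1-2/p)}\|u\|_{V^2}$ for all $p\ge2$. In particular $V^2\subset U^p$ for $p>2$.

**(F2)** If $f\in L^1L^2$, then $\|\mathcal Df\|_{U^2}\lesssim\sup_{\|\phi\|_{V^2}\le1}|\iint f\phi|$.

The Strichartz estimates of [KPV1], applied to atoms, give
$$\|u\|_{L^qL^r}\lesssim\lambda^{-1/q}\|u\|_{U^q},\qquad \tfrac2q+\tfrac1r=\tfrac12,\quad 4<q<\infty, \tag{2.1}$$
for $u$ with frequencies $|\xi|\approx\lambda$. Define
$$\|u\|_{LS}=\sup_{\kappa>0}\ \sup_{\dot y\ge\kappa^2/2}\kappa^{1/2}\big\|\langle\kappa(x-y(t))\rangle^{-1}(|u_x|+\kappa|u|)\big\|_{L^2L^2},$$
$$[u]_\lambda=\lambda^{-1/6}\big(\|P_\lambda u\|_{V^2}+\|P_\lambda u\|_{LS}\big),\qquad \|u\|_Z=\sup_\lambda[u]_\lambda,$$
$$\|u\|_X=\sup_\lambda\lambda^{-1/6}\|P_\lambda u\|_{V^2},\qquad\|u\|_W=\sup_\lambda\lambda^{-1/6}\|P_\lambda u\|_{L^8L^8}.$$
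By (2.1) and Bernstein's inequality, $\|u\|_W\lesssim\|u\|_X\le\|u\|_Z$. These three norms are invariant under
$$u\mapsto\kappa^{-2/3}u(\kappa^{-3}t,\kappa^{-1}x),\qquad\kappa\in2^{\mathbb Z}. \tag{2.2}$$

On a bounded interval the same inequalities give
$$\|P_\lambda u\|_{L^{16/3}L^8}\lesssim_I\min(\lambda^{1/2},\lambda^{-1/48})\|u\|_X . \tag{2.3}$$
Thus $u^4\in L^{4/3}L^2$ for $u\in X$. A *solution* of (1.1) is a function that lies in $X$ on bounded intervals and satisfies Duhamel's formula.

Fix a Lipschitz path with $\dot y\ge1/2$, and put $\omega=\langle x-y(t)\rangle^{-1}$. The function $P_\lambda u$ is the convolution of $\partial_xP_\lambda u$ with a kernel of $L^1$ norm $O(\lambda^{-1})$. Since the family of paths is translation invariant,
$$\|\omega P_\lambda u\|_{L^2L^2}\lesssim\lambda^{1/6}\langle\lambda\rangle^{-1}[u]_\lambda,\qquad\|\omega u\|_{L^2L^2}\lesssim\|u\|_Z . \tag{2.4}$$

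In the next two lemmas, $\theta>0$ is any sufficiently small number.

**Lemma 2.1.**

(a) If $u=S(t)u_0+\mathcal D(f+g_x)$, then
$$\|u\|_{V^2}+\|u\|_{LS}\lesssim\|u_0\|_2+\|\omega^{-1}f\|_{L^2L^2}+\|\omega^{-1}g\|_{L^2L^2}.$$
Moreover $\|u\|_{LS}\lesssim\|u\|_{U^2}$ for all $u\in U^2$, and $\|S(t)u_0+\mathcal Df\|_Z\lesssim\|u_0\|_B+\|f\|_{L^1B}$.

(b) $[\mathcal Dg_x]_\lambda\lesssim\min(\lambda^{1/3},\lambda^{-1/15})\,\|\omega^{-2}g\|_{L^2L^{5/3}}$.

(c) Let $f=b(t)\phi(t,x-y(t))$, with $\phi(t,\cdot)$ bounded in the Schwartz class. Then
$$[\mathcal Df]_\lambda\lesssim\min(\lambda^{1/3},\lambda^{-2})\|b\|_{L^1},\qquad\|\mathcal Df\|_Z\lesssim\|b\|_{L^1}^{2/3}\|b\|_{L^2}^{1/3}.$$

(d) $\|\omega u\|_{L^4L^4}+\|\omega u\|_{L^6L^5}\lesssim\|u\|_W^\theta\|u\|_Z^{1-\theta}$.

*Proof.* (a) We use Kato's identity [K]. Take $\kappa>0$ and a path $\tilde y$ of speed at least $\kappa^2/2$. Put $\tilde\omega=\langle\kappa(x-\tilde y)\rangle^{-1}$ and
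$$\gamma=4+\arctan\frac{x-y}4+\arctan\frac{\kappa(x-\tilde y)}4\approx1.$$
Then
$$\frac d{dt}\int\gamma u^2=\int\big((\gamma_t+\gamma_{xxx})u^2-3\gamma_xu_x^2\big)+2\int\big(\gamma uf-(\gamma u)_xg\big).$$
Since $|\arctan'''|\le2\arctan'$, the first integral on the right is at most $-C^{-1}\int\mathcal E$, where
$$\mathcal E=\omega^2(u_x^2+u^2)+\kappa\tilde\omega^2(u_x^2+\kappa^2u^2).$$
Since $\gamma_x\lesssim1+\kappa^{3/2}\tilde\omega$, the second is $O\big(\int\mathcal E^{1/2}\omega^{-1}(|f|+|g|)\big)$. This gives the $L^\infty L^2$ and $LS$ bounds.

For the $V^2$ bound, apply the $L^\infty L^2$ bound with zero data on each interval of a partition, and sum the squares. The remaining assertions follow by testing atoms and by (F2).

(b) Fix $t$ and translate so that $y=0$. The functions $\hat g$ and $\hat g'$ are bounded in $L^{5/2}\cap L^\infty$ by $C\|\langle x\rangle^2g\|_{5/3}$. By Plancherel and Hölder,
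$$\|\langle x\rangle P_\lambda g_x\|_2\lesssim\lambda^{1/2}\|\langle x\rangle^2g\|_{5/3}\quad(\lambda\le1),\qquad \|\langle x\rangle P_\lambda g\|_2\lesssim\lambda^{1/10}\|\langle x\rangle^2g\|_{5/3}\quad(\lambda\ge1).$$
Now apply (a).

(c) The first bound follows from (F2) and $\|P_\lambda\phi\|_2\lesssim\min(\lambda^{1/2},\lambda^{-2})$. Also $\|\langle x\rangle P_\lambda\phi\|_2\lesssim\lambda^{-1/2}$, so (a) gives $[\mathcal Df]_\lambda\lesssim\lambda^{-2/3}\|b\|_{L^2}$. Take the geometric mean with weights $2/3$ and $1/3$.

(d) Let $\|u\|_Z=1$ and $f=\omega P_\lambda u$. For $q\ge2$,
$$\|f\|_{L^qL^2}\lesssim\lambda^{1/6}\langle\lambda\rangle^{-2/q},\qquad\|f\|_{L^6L^6}\lesssim1,\qquad\|f\|_{L^8L^8}\le\lambda^{1/6}\|u\|_W.$$
Hölder's inequality gives
$$\|f\|_{L^4L^4}\le\min\big(\|f\|_{L^2L^2}^{1/4}\|f\|_{L^6L^6}^{3/4},\ \|f\|_{L^2L^2}^{1/3}\|f\|_{L^8L^8}^{2/3}\big),$$
$$\|f\|_{L^6L^5}\le\min\big(\|f\|_{L^6L^2}^{1/10}\|f\|_{L^6L^6}^{9/10},\ \|f\|_{L^3L^2}^{1/5}\|f\|_{L^8L^8}^{4/5}\big).$$
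So both norms are $\lesssim\min(\lambda,\lambda^{-1})^{1/60}$, and both are $\lesssim\langle\lambda\rangle\|u\|_W^{2/3}$. A geometric mean with small weight on the second bound is summable in $\lambda$. ∎

**Lemma 2.2.** We have
$$\|\mathcal D\partial_x(u_1u_2u_3u_4)\|_Z\lesssim\|u_1\|_W^\theta\|u_1\|_X^{1-\theta}\|u_2\|_X\|u_3\|_X\|u_4\|_X, \tag{2.5}$$
$$[\mathcal D\partial_x(u^4)]_\lambda\lesssim\|u\|_W^\theta\|u\|_X^{3-\theta}\sum_{\nu\ge\lambda/16}(\lambda/\nu)^{2/3}\,\nu^{-1/6}\|P_\nu u\|_{V^2}. \tag{2.6}$$

*Proof.* It suffices to treat bounded $I$. Let $u_1,\dots,u_5$ have frequencies in $\lambda_j/2\le|\xi|\le2\lambda_j$, and put $\mathcal I=\iint u_1\cdots u_5$. We claim that
$$|\mathcal I|\lesssim\lambda_{\max}^{-2/3}\Big(\frac{\lambda_{\min}}{\lambda_{\max}}\Big)^{1/8}\Big(\frac{\|u_1\|_{L^8L^8}}{\|u_1\|_{V^2}}\Big)^\theta\prod_{j=1}^5\lambda_j^{-1/6}\|u_j\|_{V^2}. \tag{2.7}$$
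By scaling let $\lambda_{\max}=1$, and write $\mu=\lambda_{\min}$.

Suppose the frequencies of $f$ and $g$ lie in $[-2,2]$ and their moduli are separated by $s$. The map $(\xi,\xi')\mapsto(\xi+\xi',\xi^3+\xi'^3)$ is at most two-to-one, with Jacobian $3|\xi^2-\xi'^2|\ge3s^2$. Plancherel's theorem therefore gives $\|fg\|_{L^2L^2}\lesssim s^{-1}\|f(0)\|_2\|g(0)\|_2$ for free waves. Interpolating with Bernstein's $L^\infty$ bound and testing atoms, we get
$$\|fg\|_{L^pL^p}\lesssim s^{-1}\|f\|_{U^p}\|g\|_{U^p}\qquad(2\le p<\infty). \tag{2.8}$$

We will cut the $u_j$ into pieces by sharp projections to frequency intervals. These projections are uniformly bounded on $U^p$ and $L^8L^8$. A choice of five pieces contributes only if their supports contain points $\xi_j$ with $\sum\xi_j=0$. Let $s_1\le\dots\le s_5$ be the moduli of these points. Then $s_1\ge\mu/2$ and $s_5\ge1/2$.

*A sharp bound in $U^2$.* Use intervals of length $1/100$. Three of the $\xi_j$ have the same sign, so $3s_1\le2s_5$ and $s_5-s_1\ge1/6$. Apply (2.8) with $p=2$ to the two extreme pieces, and put the other three in $L^6L^6$. This gives
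$$|\mathcal I|\lesssim\mu^{1/6}\prod_j\lambda_j^{-1/6}\|u_j\|_{U^2}. \tag{2.9}$$

*A crude bound in $U^p$, $p=9/4$.* We show that, for absolute constants $C,\vartheta>0$,
$$|\mathcal I|\lesssim\mu^{-C}\|u_1\|_{L^8L^8}^\vartheta\|u_1\|_{U^p}^{1-\vartheta}\prod_{j\ge2}\|u_j\|_{U^p}. \tag{2.10}$$
Let $s$ be a small absolute multiple of $\mu$, and use intervals of length $s/4$. There are $O(\mu^{-5})$ choices of pieces. Each piece has $L^6L^6$ and $L^8L^8$ norms $\lesssim\mu^{-1/6}\|u_j\|_{U^p}$.

Suppose first that $s_4-s_1\ge s$ and $s_5-s_2\ge s$. Put the two corresponding products in $L^{7/3}_{t,x}$ and the remaining piece in $L^7_{t,x}$. Interpolate $L^{7/3}$ between (2.8) and $\|fg\|_4\le\|f\|_8\|g\|_8$. Interpolate $L^7$ between $L^6$ and $L^8$. Every piece then carries a positive power of its $L^8$ norm, as (2.10) requires.

Otherwise four of the moduli lie in an interval $[b,b+s]$. The sum of these four frequencies is within $4s$ of $kb$ for some $k\in\{0,\pm2,\pm4\}$. The fifth has modulus at least $\mu/2>4s$, so $k\ne0$. Also $b\ge1/10$, because $1/2\le s_5\le4b+4s$. Hence, throughout the supports,
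$$\Big|\sum\xi_j^3\Big|=|k^3-k|\,b^3+O(s)\ge1/200 .$$
Choose a Schwartz function $\chi$ with $\int\chi=1$ and $\hat\chi$ supported in $|\tau|\le1/2000$. For each piece $f$ put
$$f^{lo}(t)=\int\chi(t')S(t')f(t-t')\,dt',\qquad f^{hi}=f-f^{lo}.$$
The space-time Fourier transform of $f^{lo}$ is supported in $|\tau-\xi^3|\le1/2000$. So the product of five low parts has integral zero.

On frequencies $|\xi|\le2$, the map $f\mapsto f^{lo}$ is convolution with a space-time Schwartz function. It is therefore bounded on every $L^q_{t,x}$. Splitting the $t$-integral into arithmetic progressions of step $|t'|$ gives
$$\int\|f(t)-S(t')f(t-t')\|_2^p\,dt\le|t'|\,\|f\|_{V^p}^p .$$
With Bernstein's inequality this yields $\|f^{hi}\|_{L^pL^p}\lesssim\|f\|_{U^p}$. Put one high part in $L^{7/3}$, interpolated between $L^p$ and $L^8$. Put the other four factors in $L^7$, as before. This proves (2.10).

*Interpolation.* Decompose $u_j=\sum_nu_{j,n}$ by (F1), preserving frequency supports. Take a geometric mean of (2.9) and (2.10), with small weight on (2.10). The term with indices $n_1,\dots,n_5$ is then
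$$\lesssim\mu^{1/7}2^{-\epsilon\sum n_j}\prod\lambda_j^{-1/6}\|u_j\|_{V^2}$$
for some $\epsilon>0$. Sum these terms, and take another geometric mean with (2.10). This proves (2.7).

*Summation.* Apply (F2) and (2.7) with $u_5=\partial_xP_\lambda\phi$. Expand the four inputs dyadically, which (2.3) justifies. Their largest frequency $\nu$ satisfies $\nu\ge\lambda/16$, so $\lambda_{\max}\approx\nu$. The sum of $(\lambda_{\min}/\nu)^{1/8}$ over the other three input frequencies is $O(1)$. The remaining factor is
$$\lambda^{-1/6}\lambda^{5/6}\nu^{-2/3}=(\lambda/\nu)^{2/3}.$$
This gives (2.5). For (2.6), put the $L^8$ factor on one of those other three inputs. ∎

## 3. The linearized flow at one soliton

Put $\Lambda Q_c=\partial_cQ_c$ and $L=-\partial_x^2+c-4Q_c^3$. Let $M(u)=\frac12\int u^2$ and $E(u)=\int(\frac12u_x^2-\frac15u^5)$. Then
$$LQ_c'=0,\qquad L\Lambda Q_c=-Q_c,\qquad\langle\Lambda Q_c,Q_c\rangle=\partial_cM(Q_c)>0 .$$
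By Weinstein [W], the $L^2$ kernel of $L$ is spanned by $Q_c'$, and $L$ is positive definite on $\{Q_c,Q_c'\}^\perp$. Define
$$\mathcal V_ch=-\partial_x(4Q_c^3h)-\frac{\langle h,Q_c\rangle}{\langle\Lambda Q_c,Q_c\rangle}\Lambda Q_c-\frac{\langle h,Q_c'\rangle}{\|Q_c'\|_2^2}Q_c' .$$
Let $\mathcal V_{c,y}$ be the same operator centred at $y$. The two rank-one terms damp the neutral modes, so the next lemma needs no orthogonality condition.

**Lemma 3.1.** Let $c^0\in[1,K]$. Suppose that $|c(t)-c^0|+|\dot y(t)-c^0|$ is sufficiently small on $[0,T]$, depending only on $K$. If $e^{x/4}h\in C^1([0,T];H^3)$, $h(0)=0$ and $h_t+h_{xxx}-\mathcal V_{c,y}h=F$, then
$$\|e^{(x-y)/4}h\|_{L^2H^1}\lesssim_K\|e^{(x-y)/4}F\|_{L^2H^{-1}} .$$

*Proof.* Put
$$\mathcal A_c^0=-(\partial_x-\tfrac14)^3+c(\partial_x-\tfrac14),\qquad\tilde{\mathcal V}_c=e^{x/4}\mathcal V_ce^{-x/4},\qquad\mathcal A_c=\mathcal A_c^0+\tilde{\mathcal V}_c .$$
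We claim that
$$\|(\zeta-\mathcal A_c)^{-1}\|_{H^{-1}\to H^1}\lesssim_K1\qquad(\operatorname{Re}\zeta\ge0,\ 1\le c\le K). \tag{3.1}$$

Assume this for now. The function $\phi(t,x)=e^{x/4}h(t,x+y(t))$ solves $\phi_t=\mathcal A_{c^0}\phi+f$, where
$$f=e^{x/4}F(t,x+y)+(\dot y-c^0)(\partial_x-\tfrac14)\phi+(\tilde{\mathcal V}_{c(t)}-\tilde{\mathcal V}_{c^0})\phi .$$
The symbol of $\mathcal A_c^0$ has real part $-\frac14(c-\frac1{16}+3\xi^2)$, and $\tilde{\mathcal V}_c:H^1\to L^2$ is bounded. So the equation is parabolic. Extend $f$ by zero for $t>T$, and continue $\phi$ as a solution, which grows at most exponentially. The Laplace transform, (3.1) and the Paley–Wiener theorem give $\|\phi\|_{L^2H^1}\lesssim\|f\|_{L^2H^{-1}}$. Absorbing the last two terms of $f$ proves the lemma.

*Reduction of (3.1) to eigenvalues.* The free resolvent $(\zeta-\mathcal A_c^0)^{-1}$ is uniformly bounded from $H^{-1}$ to $H^1$. Its norm from $L^2$ to $H^1$ tends to zero as $|\zeta|\to\infty$. Also $\tilde{\mathcal V}_c:H^1\to H^{-1}$ is compact. Hence $(\zeta-\mathcal A_c^0)^{-1}\tilde{\mathcal V}_c$ is a norm-continuous family of compact operators on $H^1$, small for large $|\zeta|$.

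By the Fredholm alternative, it suffices to show that $h=0$ whenever $\operatorname{Re}\zeta\ge0$, $e^{x/4}h\in H^1$ and
$$\zeta h+h'''-ch'=\mathcal V_ch . \tag{3.2}$$

*Behaviour at infinity.* By elliptic regularity $e^{x/4}h\in H^\infty$. So $\mathcal V_ch$ and its derivatives are $O(e^{-|x|/2})$. At $z=-b+i\xi$, the characteristic polynomial $\zeta+z^3-cz$ has real part $\operatorname{Re}\zeta+b(c-b^2+3\xi^2)$. It therefore has no root with $-1/4\le\operatorname{Re}z<0$. It has an imaginary root $i\xi$ only if $\zeta=i(\xi^3+c\xi)$, and that root is unique and simple.

Now $h=\Gamma*\mathcal V_ch$, where $\Gamma$ is the fundamental solution with $e^{x/4}\Gamma\in L^1$. On $x>0$, $\Gamma$ involves the roots with real part less than $-1/4$. On $x<0$ it involves those with nonnegative real part. Consequently $h$ decays exponentially at $+\infty$, and $h-h_-e^{i\xi x}$ decays exponentially at $-\infty$, for some constant $h_-$. The same holds for derivatives. We have $h_-=0$ if $\operatorname{Re}\zeta>0$.

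*Exclusion of eigenvalues.* Pairing (3.2) with $Q_c$ gives $(\zeta+1)\langle h,Q_c\rangle=0$. So $h\perp Q_c$. With $g=Lh$, we obtain
$$\zeta h=g'-\frac{\langle h,Q_c'\rangle}{\|Q_c'\|_2^2}Q_c',\qquad\zeta g=Lg',\qquad g\perp Q_c',\ \Lambda Q_c . \tag{3.3}$$
Multiply the first equation by $\bar g$, integrate over $[x_0,\infty)$, take real parts, and let $x_0\to-\infty$.

If $\operatorname{Re}\zeta>0$, the result is $\int h\,\overline{Lh}=0$. Hence $h\in\mathbb CQ_c'$.

If $\operatorname{Re}\zeta=0$, the boundary terms give
$$\xi^2(\xi^2+c)|h_-|^2=-\tfrac12(\xi^2+c)^2|h_-|^2 .$$
So $h_-=0$, and $g$ decays exponentially. With $\varphi=-Q_c'/Q_c$, we use Martel's identity
$$-2\operatorname{Re}\int\varphi\,\bar g\,Lg'=3\int\varphi'\,|g'+\varphi g|^2 .$$
To check it, scale to $c=1$. Then $\varphi=\tanh(3x/2)$, and with $s=\operatorname{sech}^2(3x/2)$ both sides equal
$$\int\tfrac92s|g'|^2+\big(18s-\tfrac{99}4s^2\big)|g|^2 .$$
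The left side of the identity vanishes by (3.3), so $g\in\mathbb CQ_c$. Since $g\perp\Lambda Q_c$, we get $g=0$. Again $h\in\mathbb CQ_c'$.

In both cases (3.3) now reads $\zeta h=-h$, so $h=0$. ∎

## 4. The a priori estimate

From now on, implicit constants depend only on $N$ and $A$ unless stated otherwise. Let $w_0\in B\cap H^\infty$. Then the data of Theorem 1 generate a global solution $u\in C(\mathbb R;H^\infty)$ by [KPV2].

Put $R_j=Q_{c_j}(\cdot-y_j)$, $\Lambda R_j=\Lambda Q_{c_j}(\cdot-y_j)$ and $w=u-\sum R_j$. Define the parameters, starting from $c_j^0,y_j^0$, by the ordinary differential equations
$$\dot c_j=\frac{\langle w,R_j\rangle}{\langle\Lambda R_j,R_j\rangle},\qquad\dot y_j=c_j-\frac{\langle w,R_j'\rangle}{\|R_j'\|_2^2}. \tag{4.1}$$
With $\mathcal V_j=\mathcal V_{c_j,y_j}$, equation (1.1) becomes
$$w_t+w_{xxx}+\partial_x(w^4+\mathcal N)=\sum_j\mathcal V_jw,\qquad\mathcal N=u^4-w^4-\sum_j(R_j^4+4R_j^3w). \tag{4.2}$$

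For Theorem 3(b) we also need to follow a fast soliton as it approaches a slow one. We therefore allow the following configurations. The set $\{1,\dots,N\}$ is partitioned into intervals, called *blocks*, such that:

- within a block, $c_j^0\le c_{j+1}^0\le2c_j^0$;
- speeds in different blocks differ by a factor of at least $2$, in either order.

Every nondecreasing sequence of speeds has such a partition.

Let $K=2^{N+1}$. For each block choose $\kappa\in2^{\mathbb Z}$ so that $c_j^0/\kappa^2\in[1,K]$ throughout the block. Write $\kappa_j$ for the value belonging to $j$. "In the units of $j$" means after the rescaling (2.2) with $\kappa=\kappa_j$. For $j<k$ put
$$\sigma_{jk}(t)=\frac{\min(c_j^0,c_k^0)^{1/2}\,(y_k(t)-y_j(t))}{1+|\log(c_k^0/c_j^0)|},\qquad\rho_{jk}(t)=e^{-\min(c_j,c_k)^{1/2}|y_k-y_j|}.$$
Let $\rho_j$ be the sum of $\rho_{kl}$ over the pairs $k<l$ in the block of $j$.

**Proposition 4.1.** Let $\|w_0\|_B\le A$ and $0<T_0\le\infty$. Suppose that $\sigma_{jk}(0)\ge D$ for all $j<k$, and that
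$$\delta=J_{T_0}(w_0)^\theta\|w_0\|_B^{1-\theta}+e^{-\theta D}$$
is sufficiently small. Let $T_1$ be the smaller of $T_0$ and the first time at which $\sigma_{jk}=D/2$ for a pair in different blocks. Then the solution of (4.1) exists on $[0,T_1)$ and satisfies (1.3) there. Moreover $\|\rho_j\|_{L^1(0,T_1)}\lesssim\delta$ in the units of $j$.

*Proof.* **Throughout this proof, quantities attached to the index $j$ are computed in the units of $j$.** The norms $X,Z,W$ do not depend on the units. Put $v=S(t)w_0$ and $\omega_j=\langle x-y_j\rangle^{-1}$.

For $T<T_1$ in the interval of existence of (4.1), let
$$\eta(T)=\delta+\|\mathcal D(1_{[0,T)}F)\|_{Z([0,\infty))}+\sum_j\Big(\sup_{[0,T]}\big(|c_j-c_j^0|+|\dot y_j-c_j|+\rho_j^{1/2}\big)+\int_0^T\rho_j\Big),$$
where $F=w_t+w_{xxx}$. The second term is comparable to $\|w-v\|_{Z([0,T))}$. It is continuous in $T$ by Lemma 2.1(a), since (4.2) shows that $F$ is locally bounded in $B$.

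Let $y$ be a path as in the definition of $J$, let $\phi$ be Schwartz, and put $q(t)=\langle v(t),\phi(\cdot-y(t))\rangle$. Then $\dot q=\langle v,(\phi'''-\dot y\phi')(\cdot-y)\rangle$. Hence
$$\|q\|_{L^\infty}\lesssim\|q\|_{H^1(0,\infty)}\lesssim J_{T_0}(w_0)\lesssim\delta. \tag{4.3}$$
In particular $\eta(0)\lesssim\delta$.

We will prove that, for a small constant $\eta_0$,
$$\eta=\eta(T)\le\eta_0\quad\Longrightarrow\quad\eta\lesssim\beta:=\eta^{2/3}(\delta+\eta^{3/2})^{1/3}. \tag{4.4}$$
Note that $\delta+\eta^{7/6}\lesssim\beta\lesssim\eta$. All time norms below are taken on $[0,T)$. Since $\eta_0$ is small, the solitons keep their spatial order. Each $y_j$ also extends to a path allowed in $J$ and in Lemma 2.1.

**Step 1: separation of blocks.** For $j\ne k$ put
$$r_{jk}=\max(\kappa_j/\kappa_k,\kappa_k/\kappa_j),\qquad\varepsilon_{jk}(t)=e^{-\min(\kappa_j,\kappa_k)|y_j-y_k|/20}.$$
These quantities do not depend on the units. Suppose $j$ and $k$ lie in different blocks. Then
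$$\varepsilon_{jk}\le\exp\Big(-\frac{D(1+|\log(c_k^0/c_j^0)|)}{40\sqrt K}\Big).$$
Also $|y_j-y_k|$ is monotone, at a rate of at least $\frac14\max(c_j^0,c_k^0)$. So the time norms of $\varepsilon_{jk}$ are bounded by its supremum times a fixed power of $r_{jk}$.

Take $\theta\le1/(80\sqrt K)$. For any fixed $m$, once $D$ is large, we get
$$r_{jk}^m\|\varepsilon_{jk}\|_{L^1\cap L^\infty}\lesssim\delta^2 \tag{4.5}$$
in the units of either index. Let $\varepsilon_j$ be the sum of $\varepsilon_{jk}$ over $k$ outside the block of $j$.

**Step 2: nonlinear terms.** Write $w=v+(w-v)$. By the definition of $J$, (2.4) and Lemma 2.1(d),
$$\|\omega_jw\|_{L^2L^2}+\|\omega_jw\|_{L^4L^4}+\|\omega_jw\|_{L^6L^5}\lesssim\eta . \tag{4.6}$$

Every monomial in $\mathcal N$ contains a soliton. It also contains either $w^2$ or two different solitons. We assign it to one of its soliton factors $R_j$ as follows.

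- If it involves different blocks, choose $j$ with the largest $\kappa_j$. In the units of $j$ all its solitons are bounded, and $R_j^{1/2}R_k\lesssim\varepsilon_{jk}$.
- If it involves one block and contains $w^2$, choose any of its solitons.
- Otherwise it has at least three soliton factors, all from one block. Bound two different ones by $R_kR_l\lesssim\rho_{kl}$, and choose $j$ from the remaining factors.

This gives $\mathcal N=\sum\mathcal N_j$ and $\mathcal N_j=\mathcal N_j^{out}+\mathcal N_j^{in}$, where
$$|\mathcal N_j^{out}|\lesssim\varepsilon_jR_j^{1/2}(1+w^2),\qquad|\mathcal N_j^{in}|\lesssim R_j(\rho_j+w^2+|w|^3). \tag{4.7}$$
Since $\|\rho_j\|_{L^2}\le\eta^{3/2}$, we obtain $\|\omega_j^{-2}\mathcal N_j\|_{L^2L^{5/3}}\lesssim\eta^{3/2}$.

Put $z=v-\mathcal D\partial_x(w^4+\mathcal N)$. Apply Lemma 2.1(b) to each $\mathcal N_j$. Expand $w^4$ in $v$ and $w-v$, and apply (2.5), with $u_1=v$ whenever $v$ occurs. This gives
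$$\|z-v\|_Z+\|\omega_jz\|_{L^2L^2}\lesssim\delta+\eta^{3/2}\lesssim\beta. \tag{4.8}$$

**Step 3: the speeds.** Fix a block $\mathcal C$ and use its units. In this step and in Step 5, sums run over $\mathcal C$ unless stated otherwise. Let $\rho$ be the common value of $\rho_j$ on $\mathcal C$, and put
$$R=\sum R_j,\qquad G=R^4-\sum R_j^4,\qquad p_j=\langle w,R_j\rangle,\qquad n(t)=\sum\|\omega_jw(t)\|_2 .$$
We have $\partial_tR_j=-c_jR_j'+\Theta_j$, where $\Theta_j=\dot c_j\Lambda R_j-(\dot y_j-c_j)R_j'$. By (4.1),
$$|\dot c_j|+|\dot y_j-c_j|\lesssim n,\qquad\langle\Theta_j,R_j\rangle=\frac d{dt}M(R_j)=p_j .$$
For $j\ne k$ in $\mathcal C$, the bound $R_jR_k\lesssim\rho^{7/8}R_k^{1/8}$ gives
$$\langle R_j,R_k\rangle\lesssim\rho^{7/8},\qquad|\langle\Theta_k,R_j\rangle|\lesssim n\rho^{7/8}. \tag{4.9}$$

For every index $k$, write
$$\mathcal V_kw-\partial_x\mathcal N_k=\partial_xg_k-\dot c_k\Lambda R_k,\qquad g_k=-4R_k^3w+(\dot y_k-c_k)R_k-\mathcal N_k . \tag{4.10}$$
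Then (4.2) takes the form
$$w_t+\partial_x\Big(w_{xx}+(R+w)^4-\sum R_k^4\Big)=-\sum\Theta_k+\Phi,$$
$$\Phi=\sum_{k\notin\mathcal C}(\partial_xg_k-\dot c_k\Lambda R_k)-\sum_{k\in\mathcal C}\partial_x\mathcal N_k^{out}.$$

We claim that $\int|\langle\Phi,R_j\rangle|\,dt\lesssim\delta^2$ for $j\in\mathcal C$. For the second sum in $\Phi$, this follows from (4.5)–(4.7). For $k\notin\mathcal C$, the functions $R_k^{-1/4}g_k$ and $R_k^{-1/4}\dot c_k\Lambda R_k$ are $O(1)$ in $L^2L^1$ in the units of $k$. Moreover $R_k^{1/4}(R_j+|R_j'|)\lesssim r_{jk}^m\varepsilon_{jk}$ for an absolute $m$. Changing units costs a fixed power of $r_{jk}$. So (4.5) and Cauchy–Schwarz in time prove the claim.

Define the error
$$e(t)=n^2+\rho^{7/4}+\sum\big(\|\omega_jw\|_4^4+|\langle\Phi,R_j\rangle|\big).$$
Since $\int\rho^{7/4}\le\eta^{5/2}$, we have
$$\int_0^Te\lesssim\|n\|_{L^2}^2+\beta^2\lesssim\eta^2 . \tag{4.11}$$

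Now differentiate $p_j$. The term $\langle w_{xx}+4R_j^3w-c_jw,R_j'\rangle$ vanishes because $LQ_c'=0$. The term $\langle(R^3-R_j^3)w,R_j'\rangle$ is $O(\rho n)$. The terms of higher order in $w$, including $\langle w,\Theta_j\rangle$, are $O(e)$. Using (4.9), we find
$$\dot p_j+p_j=\langle G,R_j'\rangle+O(e). \tag{4.12}$$
Here $|\langle G,R_j'\rangle|\lesssim\rho$, and $|p_j(0)|\lesssim\delta$ by (4.3). Young's inequality gives $\|p_j\|_{L^q}\lesssim\delta+\|\rho\|_{L^q}+\eta^2$ for $1\le q\le\infty$. Since $|\dot c_j|\approx|p_j|$,
$$\|\dot c_j\|_{L^1}\lesssim\eta,\qquad\|\dot c_j\|_{L^2}+\|p_j\|_{L^\infty}\lesssim\delta+\eta^{3/2}. \tag{4.13}$$

**Step 4: the triangular estimate.** In this step indices range over $1,\dots,N$. Put $h_j=\mathcal D\mathcal V_jw$, so that $w=z+\sum h_j$. In the units of $j$, let
$$\chi_j=e^{-|x-y_j|/4},\qquad a_j=\|\chi_jw\|_{L^2L^2},\qquad b_j=\|e^{(x-y_j)/4}h_j\|_{L^2L^2}.$$
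Lemma 2.1(b), (c) and (4.13) give
$$\|h_j\|_Z\lesssim a_j+\beta . \tag{4.14}$$

For $t\ge0$, the operator $e^{x/4}S(t)e^{-x/4}=e^{-t(\partial_x-1/4)^3}$ is bounded on every $H^s$. So $h_j$ has the regularity required in Lemma 3.1. We also have
$$(\partial_t+\partial_x^3-\mathcal V_j)h_j=\mathcal V_j(w-h_j),\qquad\|e^{(x-y_j)/4}\mathcal V_jf\|_{H^{-1}}\lesssim\|\chi_jf\|_2 .$$
Lemma 3.1 and (4.8) therefore yield
$$a_j+b_j\lesssim\|\chi_j(w-h_j)\|_{L^2L^2}\lesssim\beta+\sum_{k\ne j}\|\chi_jh_k\|_{L^2L^2}.$$

For $k>j$, the $k$-th term is $\lesssim a_k+\beta$ by (2.4) and (4.14).

For $k<j$, split the line at $(y_k+y_j)/2$. To the left, $\chi_j\lesssim\varepsilon_{jk}\omega_j$. To the right, $\chi_j\le1\le\varepsilon_{jk}e^{\kappa_k(x-y_k)/4}$. Changing units multiplies an $L^2L^2$ norm by at most $r_{jk}^{4/3}$. Hence
$$\|\chi_jh_k\|_{L^2L^2}\lesssim\tau(a_k+b_k+\beta),\qquad\tau=\max_{j\ne k}r_{jk}^{4/3}\|\varepsilon_{jk}\|_{L^\infty}.$$
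The number $\tau$ tends to zero with $\eta_0$. For different blocks this follows from (4.5), and within a block from $\rho\le\eta_0^2$. We have shown that
$$a_j+b_j\lesssim\beta+\sum_{k>j}a_k+\tau\sum_k(a_k+b_k).$$
Induct downward from $j=N$, and then absorb the terms containing $\tau$. This gives $a_j+b_j\lesssim\beta$ for all $j$.

By (4.8), (4.14), (2.4), (4.1) and (4.3), it follows that
$$\|w-v\|_Z+\|\omega_jw\|_{L^2L^2}+\|\dot y_j-c_j\|_{L^2\cap L^\infty}\lesssim\beta . \tag{4.15}$$
In particular (4.11) improves to $\int_0^Te\lesssim\beta^2$.

**Step 5: repulsion.** Return to the block $\mathcal C$. Define
$$m_j=\tfrac12\langle R_j,R\rangle+p_j,\qquad f_{jk}=\tfrac12\big(\langle R_j^4,R_k'\rangle-\langle R_k^4,R_j'\rangle\big)=-f_{kj}.$$

First we show that $f_{jk}\gtrsim\rho_{jk}$ for $j<k$. Put $\ell=y_k-y_j$, which is large. Then
$$\langle R_j^4,R_k'\rangle=\int_0^\infty|(Q_{c_j}^4)'(x)|\,\big(Q_{c_k}(\ell-x)-Q_{c_k}(\ell+x)\big)\,dx\gtrsim e^{-\sqrt{c_k}\,\ell}.$$
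Indeed the integrand is nonnegative, and $1/2\le x\le1$ already gives the lower bound. By symmetry, $-\langle R_k^4,R_j'\rangle\gtrsim e^{-\sqrt{c_j}\,\ell}$.

Next we compute $\dot m_j$. A product of five solitons in which no index occurs more than three times contains two disjoint pairs of distinct solitons. Its integral is therefore $O(\rho^2)$. Since $|R_j'|\lesssim R_j$, this gives
$$\langle G,R_j'\rangle=\sum_{k\ne j}\langle4R_j^3R_k,R_j'\rangle+O(\rho^2)=-\sum_{k\ne j}\langle R_j^4,R_k'\rangle+O(\rho^2).$$
By (4.9) and the equation for $Q_c$, for $k\ne j$,
$$\frac d{dt}\langle R_j,R_k\rangle=(c_k-c_j)\langle R_j',R_k\rangle+O(e)=\langle R_k^4,R_j'\rangle+\langle R_j^4,R_k'\rangle+O(e).$$
Together with (4.12), these identities give $\dot m_j=-\sum_{k\ne j}f_{jk}+O(e)$. Thus, for bounded constants $s_j$,
$$\frac d{dt}\sum s_jm_j=\sum_{j<k}(s_k-s_j)f_{jk}+O(e). \tag{4.16}$$

The gradient of the energy at $R$ is $E'(R)=-\sum c_jR_j-G$. Using (4.9) and (4.12), we obtain
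$$\frac d{dt}E(R)=\sum c_j\big(\langle G,R_j'\rangle-p_j\big)+O(e)=\frac d{dt}\sum c_jp_j+O(e).$$
The $c_j^0$ are nondecreasing on $\mathcal C$. So (4.16) shows that
$$\mathcal F=E(R)-\sum c_jp_j+\sum c_j^0m_j\qquad\text{satisfies}\qquad\dot{\mathcal F}\ge-Ce .$$

Using $\langle R_j',R_k'\rangle+c_j\langle R_j,R_k\rangle=\int R_j^4R_k$, we can write exactly
$$\mathcal F=\sum(E+c_j^0M)(Q_{c_j})+\sum(c_j^0-c_j)\big(p_j+\tfrac12\langle R_j,R-R_j\rangle\big)-\Pi,$$
$$\Pi=\frac15\int\Big(R^5-\sum R_j^5\Big)-\frac12\sum_{j\ne k}\int R_j^4R_k .$$
Expanding $R^5$ shows that $\Pi\lesssim\rho$, and also that
$$\Pi\ge\frac12\sum_{j\ne k}\int R_j^4R_k\gtrsim\rho .$$
Furthermore $\partial_c(E+c_j^0M)(Q_c)=(c_j^0-c)\,\partial_cM(Q_c)$. So $(E+c_j^0M)(Q_c)$ has a nondegenerate maximum at $c=c_j^0$.

Let $d(t)=\max_j|c_j-c_j^0|$. The inequality $\mathcal F(t)\ge\mathcal F(0)-C\int_0^Te$ now gives
$$d^2+\rho\lesssim\rho(0)+\int_0^Te+d\big(\max_j|p_j|+\rho^{7/8}\big)\lesssim\beta^2+d\beta .$$
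Hence $d+\rho^{1/2}\lesssim\beta$.

Finally take $s_j=j$ in (4.16). Since $m_j=M(Q_{c_j})+p_j+O(\rho^{7/8})$,
$$\int_0^T\rho\lesssim\sum|m_j(T)-m_j(0)|+\int_0^Te\lesssim\beta .$$

**Conclusion.** Step 5 and (4.15) prove (4.4). That inequality implies $\eta\lesssim\delta+\eta^{3/2}$. By continuity, $\eta(T)\lesssim\delta$ for all $T$ under consideration. The speeds remain in a compact subset of $(0,\infty)$ and the $\dot y_j$ remain bounded, so the solution of (4.1) continues up to $T_1$. Estimates (4.13) and (4.15) give (1.3). ∎

## 5. Proof of Theorem 1

**Existence.** Suppose first that $w_0\in B\cap H^\infty$. The speeds are nondecreasing, so (1.3) makes $\sigma_{jk}$ increasing for pairs in different blocks. Thus Proposition 4.1 holds with $T_1=\infty$.

In general let $w_0^n=\sum_{\lambda\le2^n}P_\lambda w_0$. For large $n$, the kernel $k_n$ of this truncation satisfies $\int\langle\kappa_jx\rangle|k_n|\lesssim1$. Hence $\|w_0^n\|_B\lesssim\|w_0\|_B$ and $J_\infty(w_0^n)\lesssim J_\infty(w_0)$. The corresponding solutions $u^n$ satisfy (1.3) uniformly.

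On bounded intervals the parameters are uniformly Lipschitz and $u^n$ is bounded in $X$. By (2.3), $\partial_tu^n$ is bounded in $L^{4/3}H^{-4}$. Along a subsequence, the parameters converge and $u^n(t)\rightharpoonup u(t)$ in $H^{-1}$, locally uniformly in $t$.

Each $P_\lambda u^n$ then converges pointwise and boundedly. By (2.3), $u^n\to u$ in $L^4_{loc}$. So $u$ solves (1.1), and the limiting parameters solve (4.1). The bound (1.3) and the bounds on $\rho_j$ and $\varepsilon_j$ pass to the limit by lower semicontinuity. If $w_0\in H^1$, then $u$ is the $H^1$ solution of [KPV2], by continuous dependence.

**Uniqueness.** On sufficiently short intervals, a solution satisfying (1.3) has $X$ norm $O(1)$ and $W$ norm $O(\delta_0)$. Suppose two such solutions agree at the left endpoint. Then (2.5) gives $\|u-\tilde u\|_X\lesssim\delta_0^\theta\|u-\tilde u\|_X$. So they agree on the interval.

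**The parameters.** By (1.3), $c_j(t)$ converges and $y_j(t)/t\to c_j^+$. Gaps between different blocks grow linearly. Within a block the gaps are Lipschitz and $\rho_j\in L^1$, so these gaps also tend to infinity. This proves (1.4).

**Scattering.** Each $S(-t)P_\lambda w(t)$ has finite $2$-variation, so it converges in $L^2$. The limits define $w_+\in B$ with $\|w_+-w_0\|_B\lesssim\delta$. Dominated convergence in $\lambda$ gives (1.5) in $H^s$ for $s<-1/6$.

For the stronger topologies, put
$$\alpha_\lambda=[w]_\lambda,\qquad\alpha_\lambda^0=[v]_\lambda+\sum_j[\mathcal D(\partial_xg_j-\dot c_j\Lambda R_j)]_\lambda .$$
By (4.2), (4.10) and (2.6),
$$\alpha\le\alpha^0+C\delta^\theta\mathcal T\alpha,\qquad(\mathcal T\alpha)_\lambda=\sum_{\nu\ge\lambda/16}(\lambda/\nu)^{2/3}\alpha_\nu .$$
The positive operator $\mathcal T$ is bounded on the space of sequences vanishing at $0$ and $\infty$. It is also bounded on $\ell^2$ and $\ell^\infty$ with weights $\lambda^s$, uniformly for $0\le s\le7/6$. Since $\alpha\in\ell^\infty$, iteration gives
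$$\alpha\le\sum_{n\ge0}(C\delta^\theta\mathcal T)^n\alpha^0 .$$
So $\alpha$ belongs to each of these spaces that contains $\alpha^0$. Dominated convergence then gives (1.5) in the corresponding topology. In the rest of this proof, constants may depend on the solution.

*The spaces $B_0$ and $\dot H^{-1/6}$.* Lemma 2.1(b), (c), (d) and (4.7) give
$$\alpha_\lambda^0\lesssim\lambda^{-1/6}\|P_\lambda w_0\|_2+\min(\lambda^{1/3},\lambda^{-1/15}). \tag{5.1}$$
This settles both cases.

*The space $L^2$.* If $w_0\in L^2$, then (5.1) gives $\alpha_\lambda\lesssim\lambda^{-1/15}$. By (2.1), $\sum_{\lambda\ge1}P_\lambda w\in L^6L^6$. The remaining part of $w$ is bounded and satisfies (2.4). Hence $\omega_jw\in L^6L^6$, and (4.7) gives $\omega_j^{-1}g_j\in L^2L^2$.

Plancherel's theorem gives
$$\sum_{\lambda\ge1}\|\langle x\rangle P_\lambda g\|_2^2\lesssim\|\langle x\rangle g\|_2^2 . \tag{5.2}$$
By Lemma 2.1(a), (c), it follows that $\lambda^{1/6}\alpha_\lambda^0\in\ell^2$. Therefore $\lambda^{1/6}\alpha_\lambda\in\ell^2$, which proves scattering in $L^2$. The dual of (5.2), with enlarged projections, also gives $\omega_jw_x\in L^2L^2$.

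*The space $H^1$.* If $w_0\in H^1$, conservation of mass and energy and the Gagliardo–Nirenberg inequality bound $w$ in $L^\infty H^1$. Differentiating the monomials in $g_j$, we obtain
$$|\partial_xg_j|\lesssim R_j^{1/2}\big(\rho_j+\varepsilon_j+|\dot y_j-c_j|+|w|+|w_x|\big).$$
So $\omega_j^{-1}\partial_xg_j\in L^2L^2$. For $\lambda\ge1$ we have $\lambda\|\langle x\rangle P_\lambda g\|_2\lesssim\|\langle x\rangle P_\lambda g_x\|_2$. Thus (5.2) and Lemma 2.1(a), (c) give $\lambda^{7/6}\alpha_\lambda^0\in\ell^2$. This proves scattering in $H^1$. ∎

## 6. Proof of Theorem 2

**Local theory.** For data in $B_0$, solutions are taken in the closed subspace $X_0\subset X$ on which $\lambda^{-1/6}\|P_\lambda u\|_{V^2}\to0$ as $\lambda\to0$ and $\lambda\to\infty$. By Section 5, the solutions of Theorem 1 with $w_0\in B_0$ belong to this class on bounded intervals.

For $u\in X_0([0,T))$, Bernstein's inequality shows that $\|u\|_{W(I)}\to0$ uniformly as $|I|\to0$. So (2.5) gives uniqueness in $X_0$. By (2.6), the map $u\mapsto\mathcal D\partial_x(u^4)$ preserves $X_0$.

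Let $u$ be a solution, and divide $[0,T]$ into finitely many intervals on which $\|u\|_W$ is small. On each of them, (2.5) shows that
$$h\mapsto S(t-t_0)h_0-\mathcal D\partial_x\big((u+h)^4-u^4\big)$$
is a contraction on a small ball of $X_0$ when $h_0\in B_0$ is small. Hence data $\tilde u_0$ near $u(0)$ in $B_0$ generate solutions $\tilde u$ on $[0,T]$, with $\tilde u(T)$ near $u(T)$.

**The asymptotic data are well defined.** By the dispersive estimate, $S(-t)Q_c(\cdot-y(t))\to0$ in $L^\infty$. So $w_+$ is the distributional limit of $S(-t)u(t)$. Two soliton sums satisfying (1.5) then differ by $o(1)$ in $B$, and hence in $L^\infty$. By (1.4) they have the same number of solitons and the same speeds.

**Openness and continuity.** Let $u_0\in\mathcal R_N$. Condition (1.4) implies $c_1^+\le\dots\le c_N^+$. For large $T$, take $c_j^0=c_j^+$ and $y_j^0=y_j(T)\ge0$. Then (1.2) holds with $D\to\infty$ as $T\to\infty$.

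We claim that $J_\infty(S(T)w_+)\to0$. Since $J_\infty$ is a seminorm bounded by $C\|\cdot\|_B$, we may assume that $\hat w_+\in C_c^\infty(\mathbb R\setminus\{0\})$. The $L^8$ term then tends to zero by dominated convergence.

For the local term, nonstationary phase gives $b>0$ such that $|S(t)w_+(x)|\lesssim t^{-1}$ for $x\ge-bt$. For $x\le-bt$ and $y\ge0$, we have $\langle x-y\rangle^{-1}\lesssim t^{-1}$. Therefore
$$\sup_{y\ge0}\|\langle x-y\rangle^{-1}S(t)w_+\|_2\lesssim t^{-1}.$$
This is square integrable at infinity, which proves the claim.

Fix a small $\epsilon>0$. Choose $T$ large, and then $\tilde u_0$ close to $u_0$. The function
$$\tilde w_0=\tilde u(T)-\sum_jQ_{c_j^+}(\cdot-y_j(T))$$
then satisfies $\|\tilde w_0-S(T)w_+\|_B\le\epsilon$. It also satisfies the hypotheses of Theorem 1 with $A=\|w_+\|_B+1$ and $\delta\le\epsilon$. Hence $\tilde u_0\in\mathcal R_N$, and
$$\sum_j|\tilde c_j^+/c_j^+-1|+\|\tilde w_+-w_+\|_B\lesssim\epsilon .\qquad∎$$

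## 7. Proof of Theorem 3

Rescale so that $c_1^-=1$. Let $r(t)$ be the difference in (1.6). It satisfies
$$r_t=-\partial_x\Big(r_{xx}+u^4-\sum_jQ_{c_j^-}^4(\cdot-x_j-c_j^-t)\Big).$$
The expression in parentheses decays exponentially in $L^2$ as $t\to-\infty$. Integrating from $-\infty$ shows that $r(t)\in\dot H^{-1}\cap L^2\subset\dot H^{-1/6}$ for all $t$. It also shows that $r(t)\to0$ in $\dot H^{-1/6}$ as $t\to-\infty$.

We also use that $\|Q_c\|_B\approx1$, and that $\|Q_{c'}-Q_c\|_B\lesssim|c'/c-1|$ for $c'/c$ near $1$.

**Case (a).** Apply Theorem 1 at a sufficiently negative time $t_0$, with $c_j^0=1$ for every $j$ and $y_j^0=x_j+c_j^-t_0$. Then $\|w_0\|_B\lesssim\mu_*$, and $D$ is as large as we wish. Since $w_0\in H^1\cap\dot H^{-1/6}$, the conclusion follows.

**Case (b).** Put $c=c_2^-$. In this case $o(1)$ denotes a quantity that tends to zero in $B$ as $c\to0$.

*Approach.* Apply Proposition 4.1 from a sufficiently negative time, with two blocks of speeds $1$ and $c$, and with
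$$D=\frac{2c^{-1/2}}{1+|\log c|}.$$
Choose the starting time so that the gap is at least $2/c$ and $\|w_0\|_B\le c$. The gap decreases at a rate of at least $1/2$, and the estimates hold until it equals $1/c$. At that time $t_1$, for some $y$,
$$u(t_1)=Q_1(\cdot-y)+Q_c(\cdot-y-1/c)+o(1).$$

*Collision.* We now treat the slow soliton as radiation. Apply Proposition 4.1 with $N=1$, $T_0=4/c$ and
$$w_0=Q_c(\cdot-y-1/c)+o(1).$$
The norm $\|w_0\|_B$ is bounded by an absolute constant. By Bernstein's inequality, the $L^8$ part of $J_{T_0}$ for the slow soliton is $O((T_0c^{3/2})^{1/8})$. By Lemma 2.1(a), its local part is $O(\|Q_c\|_2)=O(c^{1/12})$. So $\delta\to0$ as $c\to0$.

Moreover $\|S(T_0)Q_c-Q_c\|_B\lesssim T_0c^{3/2}\to0$. Therefore
$$u(t_1+T_0)=Q_c(\cdot-y-1/c)+Q_1(\cdot-y')+o(1),\qquad y'\ge y+2/c .$$

*Separation.* The speeds are now in increasing order, and (1.2) holds with $D=c^{-1/2}/(1+|\log c|)$. The constants in Theorem 1 do not depend on $c$. So that theorem applies for small $c$ and gives the conclusion.

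**The defect.** Let $N=2$. By [MM2, Theorem 1] in case (a), and [MM1, Theorem 1.1] in case (b), $u(t)$ is the sum of two solitons and a defect $\tilde w(t)$ with
$$\|\tilde w(t)\|_{H^1(x>c_2^-t/10)}\to0,\qquad\liminf_{t\to\infty}\|\tilde w(t)\|_{H^1}>0 .$$
By density and nonstationary phase, $S(t)w_+\to0$ in $H^1(x>0)$. Hence their soliton sum and ours differ by a term tending to zero in $H^1(x>c_2^-t/10)$.

All four solitons have asymptotic speeds greater than $c_2^-/2$. So both sums tend to zero in $H^1$ on the complementary half-line. It follows that $\tilde w(t)-S(t)w_+\to0$ in $H^1(\mathbb R)$, and thus $w_+\ne0$. ∎
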